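\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\lri}{\mathfrak{o}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ad}{ad}
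\DeclareMathOperator{\ab}{ab}

\title{Representation growth of classical groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Representation zeta functions, compact $p$-adic groups, arithmetic groups}
\subjclass[2020]{Primary 11M41, 20C15; Secondary 14L24, 20G25, 22E50}

\begin{document}

\begin{abstract}
Let $\G$ be a simple algebraic group of classical type over a $p$-adic field $F$. We show that, as the rank tends to infinity, the representation zeta function of a compact open subgroup of $\G(F)$ has abscissa of convergence at most $9/32+o(1)$, and at least $1/4-o(1)$ if $\G$ is split. Both bounds hold for all arithmetic groups of classical type over number fields which have the congruence subgroup property. The corresponding bounds in the literature are $2$ and $1/15$. We also estimate the number of irreducible characters of the principal congruence quotients.
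\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
Let $F$ be a finite extension of $\Q_p$ with ring of integers $\lri$ and residue field of cardinality $q$. Let $\G$ be a connected absolutely almost simple group of dimension $d$ over $F$ or over a number field. We call $\G$ \emph{classical of degree $N$} if its Lie algebra $\g$ is a form of $\mathfrak{sl}_N$, $\mathfrak{so}_N$ or $\mathfrak{sp}_N$, so that $N$ is the size of the matrices.

The representation zeta function of a group $\Gamma$ is $\zeta_\Gamma(s)=\sum_\chi\chi(1)^{-s}$, where $\chi$ runs over the finite dimensional irreducible complex characters, continuous ones if $\Gamma$ is profinite. Its abscissa of convergence $\alpha(\Gamma)$ is the degree of polynomial growth of the number of characters of bounded degree. This paper is concerned with $\alpha(\Gamma)$ for compact open and arithmetic subgroups of classical groups.

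Krakovski, Onn and Singla \cite{KOS} constructed the regular characters of $\mathrm{SL}_N(\lri)$ and $\mathrm{SU}_N(\lri)$ and computed their contribution to the zeta function, which has abscissa $2/N$. For $\mathrm{SL}_N(\lri)$ with $N\le 4$ this is the abscissa of the whole zeta function \cite{Ja,AKOV1,Zo}. In large rank it is not, because Larsen and Lubotzky \cite{LL} proved that $\alpha\ge 1/15$ for all isotropic groups. The growth is then governed by non-regular characters, of which there is no classification. Aizenbud and Avni \cite{AA1,AA2} showed that $\alpha$ is also bounded above independently of the rank, by proving that representation varieties of surface groups have rational singularities. Their constants were lowered by Kapon \cite{Ka}, and brought down to $2$ by Budur \cite{Bu} for $\mathrm{SL}_N$ and by Herbig, Schwarz and Seaton \cite{HSS} in general. That method sees the zeta function only at positive even integers and cannot go below $2$. Determining the abscissae of arithmetic groups is posed as an open problem in \cite[\S1.2]{AKOV3}.

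\subsection{Main results}
We confine the abscissa in large rank to an interval of length $1/32$. In the three theorems below $C$ is an absolute constant.

\begin{thmABC}\label{thm:local}
Let $\G$ be classical of degree $N$ over $F$ and let $K$ be a compact open subgroup of $\G(F)$. Then
\[
\alpha(K)\le \frac{9}{32}+CN^{-1/5}.
\]
If $\G$ is split then $\alpha(K)\ge \frac14-CN^{-1}$.
\end{thmABC}

There is no restriction on $p$. The lower bound needs some hypothesis on $\G$, since the norm one group of a division algebra of degree $N$ has abscissa $2/N$; see \cite[Theorem 7.1]{LL}.

Our second result is the global counterpart. An arithmetic group has the \emph{weak congruence subgroup property} if its congruence kernel is finite.

\begin{thmABC}\label{thm:global}
Let $\G$ be simply connected and classical of degree $N$ over a number field, and let $\Gamma=\G(\mathcal O_S)$ be an infinite $S$-arithmetic group with the weak congruence subgroup property. Then
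\[
\frac14-CN^{-1}\le\alpha(\Gamma)\le\frac{9}{32}+CN^{-1/5}.
\]
\end{thmABC}

For instance, if $N$ is large then $\mathrm{SL}_N(\Z)$ and $\mathrm{Sp}_N(\Z)$ have between $X^{0.249}$ and $X^{0.282}$ irreducible representations of dimension at most $X$, for all large $X$.

The same method counts characters by level. Fix a model of $\G$ over $\lri$ and let $k_\ell$ be the number of irreducible characters of $\G(\lri)$ that are trivial on the $\ell$-th principal congruence subgroup. For $\mathrm{SL}_N$ about $q^{(N-1)\ell}$ of them are regular \cite{KOS}.

\begin{thmABC}\label{thm:numbers}
Let $\G$ be classical of degree $N$ over $F$. Then
\[
\limsup_{\ell\to\infty}\frac{\log_q k_\ell}{\ell d}\le\frac18+CN^{-2/3}.
\]
If $\G$ is split then the lower limit is at least $\frac1{12}-CN^{-1}$.
\end{thmABC}

The orbit method turns the zeta function into an integral over $\g(F)$. This is a height integral on an equivariant compactification of a vector group, as studied by Chambert-Loir and Tschinkel \cite{CLT}, and its abscissa is determined by one boundary divisor. A general point of that divisor carries a Lagrangian subalgebra of $\g[\ee]/(\ee^2)$, a refinement of the shadows of \cite{AKOV2}. We show that each grading of $\g$ bounds the abscissa in terms of this subalgebra and its abelianisation. A good grading is then found by solving a variational problem, with the help of the Kempf--Ness theorem \cite{KN}.

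We expect that the abscissa of the split groups tends to $1/4$, but we do not prove this. Our upper bound is a ratio of two estimates, given in Theorem~\ref{thm:grading}. The estimate $d/4$ for the numerator matches the lower bound. The gap comes from the denominator, where we obtain $16d/9$ and would need $2d$.

\subsection{Organisation of the paper}
Section~\ref{sec:notation} fixes notation. In Section~\ref{sec:compact} we introduce the compactification, state a geometric form of the upper bounds (Theorem~\ref{thm:geometric}) and prove a numerical criterion for them. Section~\ref{sec:grading} constructs the grading. Theorem~\ref{thm:geometric} is proved in Section~\ref{sec:levi}, and Theorems~\ref{thm:local}, \ref{thm:global} and~\ref{thm:numbers} are deduced from it in Section~\ref{sec:enum}.

\section{Notation and preliminary remarks}\label{sec:notation}

We write $t_+=\max(t,0)$. Constants implied by $O(\cdot)$ are absolute. Those implied by $\ll$, $\gg$ and $\asymp$ may depend on the group.

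\subsection{Groups and Lie algebras}
Over $\C$ we realise $\g$ in the matrix algebra $\M_N$ so that it is stable under the conjugate transpose $a\mapsto a^*$, and so that the diagonal matrices in the corresponding connected group $G$ form a maximal torus $T$. There is a decomposition of $\g$-modules $\M_N=\g\oplus\g'$. For $\mathfrak{sl}_N$ the complement $\g'$ consists of the scalars. Otherwise $\g$ and $\g'$ are the $(-1)$- and $(+1)$-eigenspaces of the adjoint involution $\dagger$. The Killing form is $c\tr(ab)$, where $c=2N$, $N-2$ or $N+2$ for $\mathfrak{sl}_N$, $\mathfrak{so}_N$ or $\mathfrak{sp}_N$. In all cases $cN/2=d+O(N)$.

\subsection{Characters and the orbit method}\label{subsec:orbit}
Fix a basis of $\g(F)$. Let $|x|$ be the maximum norm, and let $H(x)\ge1$ be the largest absolute value of a minor of $\ad x$, the empty minor included. For a sufficiently small Lie lattice $L\subset\g(F)$, the irreducible characters of $\exp L$ correspond to the orbits in the Pontryagin dual $\g(F)/L^\perp$ of $L$, compatibly with levels. The orbit of $x$ has size $\asymp H(x)$, and the degree of the character is the square root of this size; see \cite{Ja,AKOV1}. The abscissa is a commensurability invariant \cite{LM}. Hence $\alpha(K)$ is the abscissa of convergence of
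\begin{equation}\label{eq:integral}
\int_{\g(F)}H(x)^{-1-s/2}\,dx .
\end{equation}
Likewise, up to a bounded factor and a bounded shift of $\ell$, the number $k_\ell$ equals
\begin{equation}\label{eq:classes}
\int_{|x|\le q^\ell}H(x)^{-1}\,dx .
\end{equation}

\subsection{Filtrations}
The \emph{degrees} of a finite dimensional space $U$ with a decreasing rational filtration are its jumps, counted with multiplicity, and $\deg U$ is their sum. Subspaces and quotients carry the induced filtrations, for which $\deg$ is additive. A bijection that respects filtrations does not decrease $\deg$. We filter a graded space by the subspaces of degree $\ge i$. Thus the degrees of a subspace are those of its lowest terms.

\subsection{Norms}
We equip $\M_N(\C)$ with the inner product $\langle a,b\rangle=\tr(ab^*)$. For operators $\|\cdot\|$ is the Hilbert--Schmidt norm and $\|\cdot\|_1$ is the trace norm. We shall use that $\sum_k|\langle \cE Ay_k,By_k\rangle|\le\|\cE\|_1$ if $(y_k)$ is orthonormal and $A,B$ are contractions.

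\begin{lemma}\label{lem:trace}
Let $u_k,v_k\in\M_N(\C)$ with $(v_k)$ orthonormal. The operators $z\mapsto\sum u_kzv_k$ and $z\mapsto\sum v_kzu_k$ have trace norm at most $N(\sum\|u_k\|^2)^{1/2}$.
\end{lemma}

\begin{proof}
They have Hilbert--Schmidt norm $(\sum\|u_k\|^2)^{1/2}$ and rank at most $N^2$.
\end{proof}

\section{A compactification of $\g$}\label{sec:compact}

\subsection{Lagrangian subalgebras}
Let $\fd=\g\oplus\ee\g$ with $\ee^2=0$. This is the Lie algebra of $G_\ee=G\ltimes\g$. The coefficient of $\ee$ in the Killing form is a non-degenerate invariant form on $\fd$, and a subalgebra is \emph{Lagrangian} if it is its own annihilator. The group $\cG=G_\ee\rtimes\mathbb G_m$ acts on $\fd$, the last factor rescaling $\ee$. It also acts on the variety $\g$, by conjugation, translation and scaling. The stabiliser of $x\in\g$ in $\fd$ is the Lagrangian subalgebra
\[
\Lambda_x=\{z+\ee[x,z]\mid z\in\g\},
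\]
whose Pl\"ucker coordinates are the minors of $\ad x$.

By equivariant resolution of singularities \cite{Ko}, over any ground field $k$ of characteristic zero there is a smooth projective $\cG$-variety $Y\supset\g$ with the following properties. The boundary $\partial Y=Y\smallsetminus\g$ is a divisor with simple normal crossings, and both the inclusion $\g\to\mathbb P(\g\oplus k)$ and the map $x\mapsto\Lambda_x$ extend to morphisms on $Y$. Let $\cL\subset\g\oplus k$ and $\cS\subset\fd$ be the pullbacks to $Y$ of the tautological bundles. The fibres $\Lambda_y$ of $\cS$ are Lagrangian subalgebras. Put $\cQ=\fd/\cS$ and $\cT=T_Y(-\log\partial Y)$. The action of $\fd$ induces a map
\[
\rho:\cQ\longrightarrow\cT
\]
which is an isomorphism over $\g$. The projections $\cL\to k$ and $\cS\to\fd/\ee\g$ and the map $\rho$ give $\cG$-invariant sections
\[
s_0\ \text{ of }\ \cL^{-1},\qquad s_1\ \text{ of }\ (\det\cS)^{-1},\qquad s_2\ \text{ of }\ \det\cT\otimes(\det\cQ)^{-1},
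\]
none of which vanishes on $\g$. For a geometric component $D$ of $\partial Y$ let $\ell_D$, $h_D$ and $m_D$ be their respective orders of vanishing along $D$. Thus $\ell_D\ge1$ is the order of the pole of $x$, and $h_D\ge1$ is the largest order of a pole of a minor of $\ad x$. The section $s_1$ is also the determinant of $\ee\g\to\cQ$. So if $z_D$ are local equations of the components, then
\begin{equation}\label{eq:volume}
dx=\prod_Dz_D^{-h_D-m_D}\cdot\omega,
\end{equation}
where $\omega$ generates the logarithmic forms of top degree. Define
\[
\kappa(\g)=\max_D m_D/h_D,\qquad \mu(\g)=\max_D m_D/\ell_D .
\]

\begin{lemma}\label{lem:pullback}
Let $\phi$ be a rational map from a smooth variety to $\g$, and let $D'$ be a prime divisor on that variety with local equation $z$. Let $\ell,h\ge0$ be the largest orders of poles along $D'$ of the coordinates of $\phi$ and of the minors of $\ad\phi$. Then $z^a\phi^*dx$ is a logarithmic form along $D'$ for some $a\le h+\min(\kappa(\g)h,\mu(\g)\ell)$. In particular $\kappa(\g)$ and $\mu(\g)$ do not depend on $Y$.
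\end{lemma}

\begin{proof}
The induced map to $Y$ is defined at the generic point of $D'$. If $n_D$ is the order of $\phi^*z_D$, then $h=\sum n_Dh_D$ and $\ell=\sum n_D\ell_D$. Logarithmic forms pull back to logarithmic forms, so we may take $a=\sum n_D(h_D+m_D)$.
\end{proof}

These invariants are unchanged by field extension, and until Section~\ref{sec:enum} we work over $\C$. The upper bounds in the introduction will follow from the next theorem.

\begin{thm}\label{thm:geometric}
There is a constant $C$ such that every classical $\g$ of degree $N$ satisfies
\[
\kappa(\g)\le\frac9{64}+CN^{-1/5},\qquad \mu(\g)\le\frac d8+CN^{4/3}.
\]
\end{thm}

\subsection{A numerical criterion}
Let $\lambda$ be a rational cocharacter of $T$, viewed as a diagonal matrix, and let $\g(w)$ be the $w$-eigenspace of $\ad\lambda$. We give $\ee^k\g(w)$ the degree $w+2k$. For a Lagrangian subalgebra $\Lambda\subset\fd$ this defines $\deg\Lambda$. We also put
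\[
\ab(\Lambda)=\sum(2-i)_+,
\]
where $i$ runs over the degrees of $\Lambda/[\Lambda,\Lambda]$.

\begin{proposition}\label{prop:criterion}
Every component $D$ of $\partial Y$ contains a $G_\ee$-orbit, disjoint from the other components, such that the following hold for all $y$ in the orbit and all $\lambda$.
\begin{enumerate}
\item If $m_D/h_D=\kappa(\g)$, then $\kappa(\g)\deg\Lambda_y\le\ab(\Lambda_y)$.
\item If $m_D/\ell_D=\mu(\g)$ and $\Lambda_y$ has no negative degree, then $2\mu(\g)\le\ab(\Lambda_y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
A positive multiple of $(\lambda,2)$ is a cocharacter $\nu$ of $\cG$. We divide all weights of $\nu$ by that multiple. By \cite{BB}, $D$ is a finite union of smooth locally closed cells $Z$ for which $(t,y)\mapsto\nu(t)y$ extends to a morphism $\mathbb A^1\times Z\to D$. By generic smoothness each map $G_\ee\times Z\to D$ is smooth over a dense open subset of $D$. There are countably many pairs $(\nu,Z)$. We take the orbit of a point which lies in all these open subsets and on no other component. Then for any $y$ in the orbit and any $\nu$, the cell $Z$ through $y$ satisfies
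\begin{equation}\label{eq:transversal}
T_yD=T_yZ+\fd\cdot y .
\end{equation}

The fibre at $y$ of an equivariant vector bundle is filtered: $e\in F^i$ if $t^{-i}\nu(t)e$ has a limit as $t\to0$. This construction is exact, and on the trivial bundle $\fd$ it gives the filtration above.

We claim that $\cT_y=F^0\cT_y+\rho(\cQ_y)$. The bundle $\cT|_D$ is an extension of $T_D(-\log\partial D)$ by the trivial line bundle, so it suffices by \eqref{eq:transversal} to show that $T_yZ$ lies in $F^0$ of the quotient. Near $(0,y)\in\mathbb A^1\times Z$, an equation of a component of $\partial D$ pulls back to a function without zeros outside $t=0$, hence to a power of $t$ times a unit. Its logarithmic derivatives along $Z$ are therefore regular. This proves the claim.

The cokernel of $\rho_y$ thus has non-negative degree, and so
\[
\deg\cQ_y-\deg\cT_y\le\deg\ker\rho_y .
\]
An element of $\fd$ whose vector field vanishes at $y$ normalises $\Lambda_y$. The normaliser of a Lagrangian subalgebra $\Lambda$ is the annihilator of $[\Lambda,\Lambda]$. Hence $\ker\rho_y$ lies in the dual of $\Lambda_y/[\Lambda_y,\Lambda_y]$. The form on $\fd$ pairs degree $i$ with degree $2-i$, so
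\begin{equation}\label{eq:ab}
\deg\cQ_y-\deg\cT_y\le\ab(\Lambda_y).
\end{equation}

If a line bundle has a regular invariant section which does not vanish at $y$, then its fibre at $y$ has non-negative degree. In case (1) the section $s_1^{m_D}s_2^{-h_D}$ is of this kind, by the maximality of $m_D/h_D$. Together with \eqref{eq:ab} this proves (1). In case (2) the section $s_0^{m_D}s_2^{-\ell_D}$ gives $\mu(\g)\deg\cL_y\le\ab(\Lambda_y)$. The line $\cL_y$ is spanned by some $e\in\g$, and $e\in\Lambda_y$ because $x\in\Lambda_x$ for all $x\in\g$. Its degree in $\g\oplus\C$ exceeds its degree in $\fd$ by $2$. Hence $\deg\cL_y\ge2$.
\end{proof}

\section{Gradings of nilpotent Lagrangian subalgebras}\label{sec:grading}

In this section we prove the following theorem.

\begin{thm}\label{thm:grading}
Let $\Lambda\subset\fd$ be a Lagrangian subalgebra whose image in $\g$ consists of nilpotent matrices. After replacing $\Lambda$ by a $G_\ee$-conjugate, there exists $\lambda$ for which all degrees of $\Lambda$ are positive and
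\[
\ab(\Lambda)\le\frac d4+O(N^{4/3}),\qquad \deg\Lambda\ge\frac{16}9\,d-O(N).
\]
\end{thm}

Elements of degree less than $1$ are the obstacle to both estimates. We choose $\lambda$ in Section~\ref{subsec:choice} so as to minimise their effect. We then show that the remaining ones produce many commutators (Section~\ref{subsec:commutators}) and cannot be too numerous (Section~\ref{subsec:count}).

\subsection{Choice of the grading}\label{subsec:choice}
For $i\in\Q$ put $\g_i=\bigoplus_{w\in i+2\Z}\g(w)$. Setting $\ee=1$ identifies the part of degree $i$ of $\g\otimes\C[\ee,\ee^{-1}]$ with $\g_i$. The preimage of $\Lambda$ in $\g\otimes\C[\ee]$ is a Lagrangian subalgebra of this loop algebra, for the form given by the coefficient of $\ee$. Let $\Lambda_i\subset\g_i$ be the space of its lowest terms of degree $i$. The system $(\Lambda_i)$ has the following properties.
\begin{enumerate}
\item[(S1)] $[\Lambda_i,\Lambda_j]\subset\Lambda_{i+j}$.
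\item[(S2)] The orthogonal complement of $\Lambda_i$ in $\g_i$ is $\{a^*\mid a\in\Lambda_{2-i}\}$.
\item[(S3)] $\bigoplus_{k\ge2}\g(i-2k)\subset\Lambda_i\subset\bigoplus_{k\ge0}\g(i-2k)$.
\item[(S4)] For $i\le0$ the elements of $\Lambda_i$ are nilpotent.
\end{enumerate}
For $i<0$, (S4) follows from (S3). For $i=0$, note in addition that the component in $\g(0)$ is the Levi component of a nilpotent element of $\bigoplus_{w\ge0}\g(w)$. With $C_i=\sum_j[\Lambda_j,\Lambda_{i-j}]$ we have
\begin{equation}\label{eq:two}
\begin{split}
\ab(\Lambda)&\le\sum_i(2-i)_+(\dim\Lambda_i-\dim C_i),\\
\deg\Lambda&=\sum_i i\Big(\dim\Lambda_i-\sum_{k\ge2}\dim\g(i-2k)\Big).
\end{split}
\end{equation}
Given a system, let $\cB$ be a disjoint union of orthonormal bases of the spaces $\Lambda_i$ with $i<1$. For $a\in\cB$ let $i_a$ be its degree and put $\sigma_a=1-i_a$.

\begin{lemma}\label{lem:balanced}
After conjugating $\Lambda$, there exist $\lambda$ and a system of subspaces $\Lambda_i\subset\g_i$, of the same dimensions as those attached to $(\Lambda,\lambda)$, which satisfies \textup{(S1)--(S4)}, \eqref{eq:two} and
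\begin{equation}\label{eq:balanced}
\sum_{a\in\cB}\sigma_a[a,a^*]=0 .
\end{equation}
\end{lemma}

\begin{proof}
We minimise $f=\sum_i(1-i)_+^2\dim\Lambda_i$ over all $\lambda$ and all conjugates of $\Lambda$. By (S3) only a bounded set of $\lambda$ matters. Cut it into finitely many rational polytopes on whose interiors the ordering of the degrees of the spaces $\ee^k\g(w)$ is constant. On each polytope, as $\Lambda$ varies, $f$ is one of finitely many convex piecewise quadratic functions with rational coefficients. So the minimum is attained at a rational $\lambda$, which we fix.

Let $M\subset G$ be the connected reductive subgroup with Lie algebra $\g_0$, and let $P\subset M$ be the parabolic subgroup with Lie algebra $\bigoplus_{k\ge0}\g(-2k)$. Each element of $P$ is the value at $\ee=1$ of an element of $G(\C[\ee])$ which preserves the grading. Thus conjugating the system by $P$ amounts to conjugating $\Lambda$.

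Consider the tensor product of the Pl\"ucker vectors of the $\Lambda_i$ with $i<1$, taken with multiplicities proportional to $1-i$. Suppose that it is unstable under $M$. By the Hilbert--Mumford criterion some cocharacter $\eta$ of $M$ satisfies $\sum_{i<1}(1-i)\deg_\eta\Lambda_i>0$, where $\deg_\eta$ refers to the filtration defined by $\eta$. Any two parabolic subgroups share a maximal torus, so after conjugation by $P$ we may assume that $\eta$ is a cocharacter of $T$. Replacing $\lambda$ by $\lambda+t\eta$ with $t>0$ small then changes $f$ by $-2t\sum_{i<1}(1-i)\deg_\eta\Lambda_i$ to first order. This contradicts minimality.

By \cite{KN} the closure of the $M$-orbit of the system therefore contains a zero of the moment map, which is the left side of \eqref{eq:balanced}. As $M=(M\cap \mathrm U_N)P$, so does the closure of the $P$-orbit. Properties (S1)--(S4) are closed and $P$-invariant, and $\dim C_i$ cannot increase in the limit.
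\end{proof}

For the rest of the section we work with this system.

\begin{lemma}\label{lem:positive}
We have $\Lambda_i=0$ for $i\le0$ and $\Lambda_i=\g_i$ for $i\ge2$. The eigenvalues of $\ad\lambda$ lie in $(-4,4)$.
\end{lemma}

\begin{proof}
Let $y\in\Lambda_j$ with $j\le0$. Pairing \eqref{eq:balanced} with $[y,y^*]$ gives
\begin{equation}\label{eq:yy}
\sum_a\sigma_a\|[y^*,a]\|^2=\sum_a\sigma_a\|[y,a]\|^2 .
\end{equation}
By (S1) the norm of $\ad y^*$ on $\Lambda_{i+j}$ is at least that of $\ad y$ on $\Lambda_i$, with equality only if $[y^*,\Lambda_{i+j}]\subset\Lambda_i$. If $j<0$, the first of these norms has the larger coefficient in \eqref{eq:yy}. Both sides must then vanish, and $[y^*,y]=0$. If $j=0$ we get $[y^*,y]\in\Lambda_0$. This matrix is Hermitian and nilpotent, so again it is zero. In both cases $y$ is normal and nilpotent, whence $y=0$. The other assertions follow from (S2) and (S3).
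\end{proof}

In particular $0<\sigma_a<1$, and $\cB$ is an orthonormal family in $\M_N$.

\subsection{Commutators}\label{subsec:commutators}

\begin{proposition}\label{prop:commutators}
$\displaystyle\sum_{0<i<2}(2-i)\dim C_i\ge2\sum_{a\in\cB}\sigma_a-8N^{4/3}$.
\end{proposition}

\begin{proof}
By \eqref{eq:balanced} we may put
\[
\Delta=\sum\sigma_aaa^*=\sum\sigma_aa^*a,\qquad E=\Delta+N^{1/3}I .
\]
Define a second inner product on $\M_N$ by $\langle x,y\rangle_E=\langle x,E^{-1}y+yE^{-1}\rangle$. Multiplication by $E$ preserves degrees modulo $2$, so the spaces $C_i$ with $0<i<2$ are mutually orthogonal for it.

Fix $i$. Consider the antisymmetric arrays $n=(n_{ab})_{a,b\in\cB}$ supported on $i_a+i_b=i$, with the norm $\|n\|^2=\sum|n_{ab}|^2/\sigma_a$. Map them to $(C_i,\|\cdot\|_E)$ by
\[
\Theta_i(n)=\sum n_{ab}\,ab=-\sum n_{ab}\,ba .
\]
For $y\in C_i$ the two expressions give
\[
\langle\Theta_i(n),y\rangle_E=\sum_a\Big\langle\sum_bn_{ab}\,b,\ a^*E^{-1}y-yE^{-1}a^*\Big\rangle .
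\]
By the Cauchy--Schwarz inequality and $\Delta\le E$,
\[
\|\Theta_i^*y\|^2\le\sum_a\sigma_a\|a^*E^{-1}y-yE^{-1}a^*\|^2\le\|y\|_E^2+2\,|\langle\cE(E^{-1/2}y),yE^{-1/2}\rangle|,
\]
where $\cE(z)=\sum\sigma_aa^*E^{-1/2}z\,aE^{-1/2}$. We have $\sum\|\sigma_aa^*E^{-1/2}\|^2\le\tr(E^{-1}\Delta)\le N$ and $E\ge N^{1/3}$. Lemma~\ref{lem:trace} therefore gives $\|\cE\|_1\le N^{4/3}$. Summing over orthonormal bases of the $C_i$ we obtain
\[
\sum_i(2-i)\dim C_i+4N^{4/3}\ge\sum_i(2-i)\|\Theta_i\|^2=\frac12\sum_{a,b}\sigma_a\sigma_b\|[a,b]\|_E^2 .
\]
For the equality, observe that the array with $n_{ab}=-n_{ba}=1$ and no other entries maps to $[a,b]$, and has squared norm $(\sigma_a+\sigma_b)/\sigma_a\sigma_b=(2-i)/\sigma_a\sigma_b$.

The right side equals $\sum\sigma_a\sigma_b\big(\|ab\|_E^2-\langle ab,ba\rangle_E\big)$. Its second part is
\[
\sum_{a,b}\sigma_a\sigma_b\langle ab,ba\rangle_E=\sum_b\sigma_b\Big\langle\sum_a\sigma_a\big(E^{-1}aba^*+abE^{-1}a^*\big),\,b\Big\rangle .
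\]
This is at most $2N^{4/3}$ by Lemma~\ref{lem:trace}, because $\tr(E^{-2}\Delta)\le N^{2/3}$. Its first part is
\[
\begin{split}
\sum_{a,b}\sigma_a\sigma_b\|ab\|_E^2&=\sum_a\sigma_a\big(\tr(E^{-1}a\Delta a^*)+\tr(\Delta aE^{-1}a^*)\big)\\
&\ge\sum_a\sigma_a\big(\tr(E^{-1}aEa^*)+\tr(EaE^{-1}a^*)\big)-2N^{4/3}.
\end{split}
\]
Diagonalising $E$ and using $t+t^{-1}\ge2$ shows that each bracket in the last sum is at least $2$.
\end{proof}

\subsection{Elements of small degree}\label{subsec:count}

\begin{proposition}\label{prop:count}
$\displaystyle\sum_{a\in\cB}\sigma_a(1+\sigma_a)\le\frac29\,d+O(N)$.
\end{proposition}

\begin{proof}
Let $\Pi_i$ and $P_i$ be the orthogonal projections of $\g$ onto $\g_i$ and $\Lambda_i$. For $a\in\cB$ and $A=\ad a$ put
\[
e_j(a)=\|P_{j+i_a}A(\Pi_j-P_j)\|^2=\|P_{j+i_a}A\|^2-\|AP_j\|^2,
\]
where the second equality uses (S1). We evaluate $e=\sum_{a,j}\sigma_ae_j(a)$ and then bound it from below.

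By \eqref{eq:balanced} we have $\sum_a\sigma_a\|P_jA\|^2=\sum_a\sigma_a\|AP_j\|^2$ for every $j$. Also $e_j(a)=0$ for $j\ge2$. Summing over $j<t$ therefore gives
\[
e=\sum_a\sigma_a\sum_{t\le j<t+i_a}\|\Pi_jA\|^2\qquad\text{for every }t\ge2 .
\]
Average over $t\in[2,4]$. Since $\Pi_j$ has period $2$ in $j$ and $\|A\|^2=c$, we get
\begin{equation}\label{eq:e}
e=\frac c2\sum_a\sigma_a(1-\sigma_a).
\end{equation}

On the other hand, by Lemma~\ref{lem:positive} the terms $e_j(a)$ with $j\le0$ add up to $\sum_{i_b\le i_a}\|[a^*,b]\|^2$. By (S2) so do the terms with $j\ge2-i_a$. Put $\cB_\tau=\{a\mid\sigma_a\ge\tau\}$ and $n(\tau)=|\cB_\tau|$. Then
\[
e\ge\sum_{a,b}\min(\sigma_a,\sigma_b)\|[a^*,b]\|^2=\int_0^1\sum_{a,b\in\cB_\tau}\|[a^*,b]\|^2\,d\tau .
\]
With all sums taken over $\cB_\tau$, the integrand is
\[
\Big\|\sum aa^*\Big\|^2+\Big\|\sum a^*a\Big\|^2-2\operatorname{Re}\sum_{a,b}\langle a^*ba,b\rangle\ge\frac2Nn(\tau)^2-2N^2 .
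\]
Here we used that the first two matrices have trace $n(\tau)$, and applied Lemma~\ref{lem:trace} to the last sum. Write $d'=cN/2$. Comparison with \eqref{eq:e} yields
\[
\frac2{d'}\int_0^1n(\tau)^2\,d\tau\le\int_0^1n(\tau)(1-2\tau)\,d\tau+O(N).
\]
Adding three times this inequality we obtain
\[
\begin{split}
\sum_a\sigma_a(1+\sigma_a)=\int_0^1n(\tau)(1+2\tau)\,d\tau
&\le\int_0^1\Big(4(1-\tau)n(\tau)-\frac6{d'}n(\tau)^2\Big)d\tau+O(N)\\
&\le\frac{2d'}3\int_0^1(1-\tau)^2\,d\tau+O(N).
\end{split}
\]
As $d'=d+O(N)$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:grading}}
The degrees of $\Lambda$ are positive by Lemma~\ref{lem:positive}. Let $\delta(w)$ be the distance from $w$ to $2\Z$, so that $\delta(i)=(2-i)-2(1-i)_+$ for $0\le i\le2$. By \eqref{eq:two}, Proposition~\ref{prop:commutators} and (S2),
\[
\ab(\Lambda)-8N^{4/3}\le\sum_{0<i<2}\delta(i)\dim\Lambda_i=\frac12\sum_w\delta(w)\dim\g(w).
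\]
Let $\lambda_1,\dots,\lambda_N$ be the entries of $\lambda$. We use a classical averaging argument: a random half of the circle $\mathbb R/2\Z$ separates $\lambda_k$ from $\lambda_l$ with probability $\delta(\lambda_k-\lambda_l)$. Hence $\sum_{k,l}\delta(\lambda_k-\lambda_l)\le N^2/2$. Up to $O(N)$ terms, the differences $\lambda_k-\lambda_l$ list the eigenvalues of $\ad\lambda$ once for $\mathfrak{sl}_N$ and twice in the other cases. So the right side above is at most $d/4+O(N)$, which proves the first estimate.

For the second, let $u_i$ and $u_i'$ be the traces of the compressions of $P_i$ to $\g(i)$ and to $\g(i-2)$. By (S2) we have $u_i+u'_{2-i}=\dim\g(i)$, and \eqref{eq:two} becomes
\begin{equation}\label{eq:deg}
\deg\Lambda=\sum_ii(u_i+u_i')=2d+2\sum_i(i-1)u_i .
\end{equation}
For $0<i<1$, Lemma~\ref{lem:positive} gives $\dim\g(i-4)=u_{4-i}$ and $\dim\Lambda_i=u_i+u_i'+u_{4-i}$. Pairing \eqref{eq:balanced} with $\lambda$ gives
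\[
\sum_{0<i<1}(1-i)\big(i\dim\Lambda_i-2u_i'-4u_{4-i}\big)=0 .
\]
After eliminating $u_i'$ this reads $2\sum_{0<i<1}(1-i)(u_i-u_{4-i})=\sum_a\sigma_a(1+\sigma_a)$. The coefficient of $u_{4-i}$ in \eqref{eq:deg} is $2(3-i)\ge2(1-i)$. Therefore $\deg\Lambda\ge2d-\sum_a\sigma_a(1+\sigma_a)$, and Proposition~\ref{prop:count} completes the proof. \qed

\section{Reduction to Levi subalgebras}\label{sec:levi}

We now treat the boundary points to which Theorem~\ref{thm:grading} does not apply.

\begin{proposition}\label{prop:levi}
Let $N\ge8$, and let $y\in\partial Y$ lie on a single component $D$. Suppose that the image of $\Lambda_y$ in $\g$ contains a non-nilpotent matrix. Then $\g$ has a proper Levi subalgebra $\fm$ which is either $\mathfrak s(\mathfrak{gl}_a\oplus\mathfrak{gl}_b)$ with $a+b=N$, or $\mathfrak{gl}_a\oplus\mathfrak{so}_b$ or $\mathfrak{gl}_a\oplus\mathfrak{sp}_b$ with $2a+b=N$, such that the following holds. Let $\fm_1,\fm_2$ be the derived algebras of the two blocks, and put $\kappa(0)=\mu(0)=0$. Then $h_D=h_1+h_2+h'$ for non-negative integers with $bh_1\le ah'$ and $ah_2\le bh'$, and
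\[
m_D\le\kappa(\fm_1)h_1+\kappa(\fm_2)h_2+8h'/N,\qquad m_D\le(\mu(\fm_1)+\mu(\fm_2)+2)\,\ell_D .
\]
\end{proposition}

\begin{proof}
Let $x\in\g$ approach $y$ along a curve. The associative algebras $\{z+\ee[x,z]\mid z\in\M_N\}$ converge to a unital subalgebra of $\M_N\oplus\ee\M_N$. It is the direct sum of $\Lambda_y$ and a subspace of $\g'\oplus\ee\g'$. Some element of $\Lambda_y$ has a non-zero eigenvalue, and the corresponding spectral idempotent $e$ belongs to this subalgebra. Hence $\Lambda_y$ contains $\xi=e-\tr(e)/N$ for $\mathfrak{sl}_N$, and $\xi=e-e^\dagger$ otherwise. As $\xi$ is semisimple, after moving $y$ by $G_\ee$ we may assume that $\xi\in\g$. It is tangent to a one-dimensional torus $A\subset G$, and its centraliser $\fm$ has the stated form.

The element $\xi$ maps to zero in $\cT_y$. So $A$ fixes $y$ and acts trivially on the normal line to $D$. The component $Y'$ of the fixed locus of $A$ through $y$ is then smooth and transversal to $D$, and it is the closure of $\fm$. From now on orders are taken along the component of $D\cap Y'$ through $y$. Let $h_1$, $h_2$ and $h'$ be the largest orders of poles of minors of $\ad x$ on $\fm_1$, $\fm_2$ and $\fm^\perp$. Their sum is $h_D$.

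Over $Y'$ the maps $\ee\g\to\cQ\to\cT$ split according to the weights of $A$. The kernel of $\rho_y$ normalises $\Lambda_y$, which contains $\xi$, so it has weight zero. Thus $\rho_y$ is an isomorphism in all other weights. In weight zero we have the maps $\ee\fm\to\cQ^A\to T_{Y'}(-\log D)$, whose determinants vanish to orders $h_1+h_2$ and $m_D$. Consequently the volume form of $\fm$, as a logarithmic form, has a pole of order $h_1+h_2+m_D$.

This form is the product of the volume forms of $\fm_1$ and $\fm_2$ and of the differentials of at most two linear coordinates $t$ on the centre. Lemma~\ref{lem:pullback} bounds the first two factors. Writing $dt=t\cdot dt/t$ gives the second bound on $m_D$.

For the first bound, choose each $t$ to be the central character of a submodule of $\fm^\perp$ of some dimension $R\ge N/4$. In general we use $\C^a\otimes\C^b$. If $b=0$ we use the exterior or symmetric square of $\C^a$, and if the second block is $\mathfrak{so}_2$ we use the two summands of $\C^a\otimes\C^2$. The determinant $f$ of $x$ on this submodule is monic of degree $R$ in $t$, with coefficients in $\C[\fm_1\oplus\fm_2]$, and it has a pole of order at most $h'$. So one of the ratios $f^{(k)}/f^{(k+1)}$ of successive $t$-derivatives, $0\le k<R$, has a pole of order at most $h'/R$. In the volume form we may replace $dt$ by this ratio times $df^{(k)}/f^{(k)}$. This gives the first bound on $m_D$.

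It remains to compare $h_1$ and $h_2$ with $h'$. For a matrix $z$ over the algebraic closure of our valued function field, let $h(z)\ge0$ be the largest order of a pole of a minor. This function is subadditive. On a block triangular matrix it is at least the sum of its values on the diagonal blocks. Let $x_1,x_2$ be the two blocks of $x$. A change of basis over the valuation ring makes $x_2$ triangular. Since $\fm^\perp$ contains $\C^a\otimes\C^b$ and its dual, we get $h'\ge2b\,h(x_1-t_0)$ for some scalar $t_0$. On the other hand $h_1\le2a\,h(x_1-t_0)$ by subadditivity. Hence $bh_1\le ah'$, and $ah_2\le bh'$ follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometric}]
Put $r=N$ for $\mathfrak{sl}_N$ and $r=N/2$ otherwise, and let $\varphi(r)=\frac9{64}+Cr^{-1/5}$. We prove by induction on $N$ that $\kappa(\g)\le\varphi(r)$ and $\mu(\g)\le d/8+CN^{4/3}$. We allow $\g=\mathfrak{so}_4$. Taking $C\ge40$ large enough, we may assume that $N$ is large.

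Let $D$ attain $\kappa(\g)$ or $\mu(\g)$, and choose $y\in D$ as in Proposition~\ref{prop:criterion}. If the image of $\Lambda_y$ in $\g$ is nilpotent, then that proposition and Theorem~\ref{thm:grading} give $\kappa(\g)\le\frac9{64}+O(N^{-2/3})$ or $\mu(\g)\le d/8+O(N^{4/3})$, respectively.

Otherwise Proposition~\ref{prop:levi} applies. The parameters $r_1,r_2$ of the two blocks satisfy $r_1+r_2=r$ and $(r-r_k)h_k\le2r_kh'$. For $\fm_k\ne0$ we have
\[
\kappa(\fm_k)\le\varphi(r_k)\le\varphi(r)(r/r_k)^{1/5}\le\varphi(r)\Big(1+\frac{r-r_k}{5r_k}\Big).
\]
Therefore $m_D\le\varphi(r)(h_1+h_2+\frac45h')+8h'/N\le\varphi(r)h_D$. The bound on $\mu(\g)$ follows from $a^{4/3}+b^{4/3}\le N^{4/3}$ and $\dim\fm^\perp\ge16$.
\end{proof}

\section{Enumeration of characters}\label{sec:enum}

\begin{proof}[Proof of Theorems~\ref{thm:local} and~\ref{thm:numbers}]
Take $Y$ over $F$. Locally on the compact manifold $Y(F)$ we have $H(x)\asymp\prod|z_D|^{-h_D}$ and $\max(1,|x|)\asymp\prod|z_D|^{-\ell_D}$. By \eqref{eq:volume} the integral \eqref{eq:integral} converges for $s>2\kappa(\g)$, and \eqref{eq:classes} is $\ll\ell^dq^{\mu(\g)\ell}$. The upper bounds now follow from Theorem~\ref{thm:geometric}.

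Suppose that $\G$ is split. Let $L$ be a Chevalley lattice, let $K$ be its stabiliser and let $\pi$ be a uniformiser. Take the diagonal cocharacter $\lambda$ with entries $2$ and $-2$ in equal numbers and at most one entry $0$. The eigenvalues of $\ad\lambda$ lie in $[-4,4]$, and the positive ones add up to $\varrho=d+O(N)$. Put $g=\lambda(\pi^t)$. Then $\pi^{4t}gL$ is a sublattice of $L$ of index $q^{4td}$, and $|KgK/K|\gg q^{t\varrho}$.

Let $U\subset L$ be a non-empty compact open set of regular elliptic elements. Such elements exist by \cite[Theorem 6.21]{PR}. Put $U_t=\pi^{-8t}KgU$. For $x\in\pi^{-8t}gU$ the form $\tr(x[\cdot,\cdot])$ is bounded on $\pi^{4t}gL$ independently of $t$. Hence $H(x)\ll q^{8td}$ on $U_t$. Also $|x|\ll q^{12t}$ on $U_t$.

By Harish-Chandra's compactness lemma, the elements of $\G(F)$ which move a point of $U$ into $U$ form a compact set. So the translates of $U$ by representatives of $KgK/K$ have bounded overlap, and $U_t$ has volume $\gg q^{8td+t\varrho}$. Therefore
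\[
\int_{U_t}H(x)^{-1-s/2}\,dx\gg q^{t(\varrho-4sd)}\qquad(s\ge0).
\]
This gives $\alpha(K)\ge\varrho/4d$. For $s=0$ it gives $k_\ell\gg q^{\varrho\ell/12}$.
\end{proof}

For the Euler product we need an estimate for $\G(\Z_p)$ itself which is uniform in $p$. As in \cite{AKOV3}, we combine the orbit method with Clifford theory.

\begin{proposition}\label{prop:uniform}
Let $\G$ be the split simply connected classical group of degree $N$ over $\Z$, with $N$ large. If $s\ge1/4$ and $s\ge2\kappa(\g)+200/N$, then $\zeta_{\G(\Z_p)}(s)-1\ll p^{-2}$ uniformly for large $p$.
\end{proposition}

\begin{proof}
In this proof implied constants depend only on $N$ and $s$. Put $K=\G(\Z_p)$, $L=\g(\Z_p)$ and $R_0=\M_N(\Z_p)$. We write $\perp$ for the dual lattice under the trace form.

Let $R$ be a ring with $pR_0\subset R\subset R_0$, stable under $\dagger$ unless $\g=\mathfrak{sl}_N$, and let $J$ be its radical. Let $K_R$ be the preimage of $R^\times$ in $K$ and put $P_R=\exp(J\cap L)$. The group $K_R/P_R$ differs from the norm one group or the unitary group of $R/J$ by a bounded index and a bounded central extension. So $[K:K_R]\asymp[L:R\cap L]$. For large $p$ the orbit method applies to $P_R$ and is compatible with restriction \cite{GSK,GS}.

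An element $x\in\g(\Q_p)$ thus determines a character $\theta$ of $P_R$, which depends only on $x+J^\perp$. Consider the ring
\[
R_x=\{u\in R\mid[u,x]\in J^\perp\}.
\]
The inertia group of $\theta$ in $K_R$ is $P_R$ times the stabiliser of $x+J^\perp$, and it equals $K_{R_x+J}$. Indeed, an element of the latter group is congruent modulo $J$ to a unit $u$ of $R_x$, which we may correct by the factor $\det(u)^{-1/N}$ or $(u^\dagger u)^{-1/2}$.

Starting from $R_0$, iterate $R\mapsto R_x+J$ until the ring no longer changes. We call the resulting sequence of rings and characters the \emph{datum} of $x$. From now on $(R,\theta)$ denotes its last term. The datum depends only on $x+J^\perp$, and its stabiliser in $K$ is $K_R$. By repeated use of the Clifford correspondence, every irreducible character of $K$ is induced from a character of $K_R$ above $\theta$, for some datum. Put $n=[L:R\cap L]\,\theta(1)$.

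We first bound the contribution of one datum. Let $z$ be the dimension of the centre of $R/J$. The group $K_R/P_R$ has a normal subgroup of index $\ll p^z$, prime to $p$, which is a central product of quasi-simple classical groups over fields of total degree at most $2z$. For large $p$ their Schur multipliers have order prime to $p$ \cite{St}. Hence $\theta$ extends to $K_R$; see \cite[Corollary 11.31]{Is}. The zeta function of a quasi-simple group of Lie type is bounded at $s$ if its Coxeter number exceeds $2/s$ \cite{LiS}. The remaining factors have rank at most $7$, and we bound their zeta functions by their class numbers. Thus $\zeta_{K_R/P_R}(s)\ll p^{15z}$.

The images of $R\cap L$ and $J\cap L$ in $L/pL$ are orthogonal, so the first has codimension at least $\frac12\big(d-\dim(R\cap L)/(J\cap L)\big)$. Now $\dim R/J\le N(N-z+1)$, and in the presence of $\dagger$ the skew part of $R/J$ has dimension at most $\frac12N(N-z+2)$. Hence $[L:R\cap L]\ge p^{(z-3)N/4}$. The datum therefore contributes $\ll p^{45}n^{-s'}$ to $\zeta_K(s)$, where $s'=s-60/N$.

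Next we compare $n$ with $H$. The form $\tr(x[u,v])$ on $R_x$, taken modulo $\Z_p$, descends to $R/J$. There it defines a derivation into the dual bimodule, which is inner because $R/J$ is separable. So after changing $x$ by an element of $J^\perp$ we have $[R_x,x]\subset R^\perp$. By projecting along $\g'$ we may keep $x$ in $\g(\Q_p)$. The radical of the form on $R\cap L$ now contains $R_x\cap L$, which has index $\theta(1)^2$. So $L$ has an isotropic sublattice of index at most $n$, and $H(x)\le n^2$.

The same bound holds on the set of $K$-conjugates of $x+(R^\perp\cap\g(\Q_p))$. This set has volume at least $[K:K_R]\,\theta(1)^2\,[L:R\cap L]\gg n^2$, and the sets attached to non-conjugate data are disjoint. The elements of $L$ have the trivial datum, which accounts for the characters of $\G(\mathbb F_p)$. We conclude that
\[
\zeta_K(s)-\zeta_{\G(\mathbb F_p)}(s)\ll p^{45}\int_{\g(\Q_p)\smallsetminus L}H(x)^{-1-s'/2}\,dx .
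\]

Take $Y$ over $\Q$. It has good reduction at almost all $p$. Summing over the residue discs on the boundary and using \eqref{eq:volume}, we find that the integral is $\ll\max_Dp^{m_D-s'h_D/2}$. Non-zero adjoint orbits have dimension at least $N$, so $h_D\ge N$. Thus the exponent is at most $-N(s'/2-\kappa(\g))\le-70$.

Finally, $\zeta_{\G(\mathbb F_p)}(1/8)$ is bounded by \cite{LiS}, and the non-trivial characters of $\G(\mathbb F_p)$ have degree $\gg p^{\operatorname{rank}\G}$ by \cite{LaS}. Hence $\zeta_{\G(\mathbb F_p)}(s)-1\ll p^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
By \cite[Theorem 1.1]{AKOV3}, $\alpha(\Gamma)$ is a finite number which depends only on the absolute root system of $\G$. We may therefore assume that $N$ is large and that $\Gamma=\G(\Z)$ with $\G$ split. This group has trivial congruence kernel \cite{Ma}, so by \cite{LL}
\[
\zeta_\Gamma(s)=\zeta_{\G(\C)}(s)\prod_p\zeta_{\G(\Z_p)}(s).
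\]
The first factor counts rational representations and has abscissa $O(1/N)$; see \cite[Theorem~5.1]{LL}. The lower bound follows from Theorem~\ref{thm:local}, and the upper bound from Theorems~\ref{thm:local} and~\ref{thm:geometric} and Proposition~\ref{prop:uniform}.
\end{proof}

\end{document}
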